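\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\Gl}{\mathfrak{gl}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\So}{\mathfrak{so}}
\newcommand{\Sym}{\mathfrak{sp}}
\newcommand{\Or}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Co}{\mathbb C}
\DeclareMathOperator{\md}{mod}
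\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cen}{cent}

\begin{document}

\title[B-orbits of arbitrary nilpotent order]{B-orbits of arbitrary nilpotent order:\\ modality and finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Or$ be a nilpotent orbit in a complex simple Lie algebra, $B$ a Borel subgroup and $\fn$ the nilradical of its Lie algebra. For $\Sl_n$ we give a closed formula, valid for every Jordan type, for the number of parameters on which the $B$ orbits in $\Or\cap\fn$ depend. This number is attained by the generic orbits of some orbital variety.

For every simple Lie algebra we then list the orbits $\Or$ such that $\Or\cap\fn$ consists of finitely many $B$ orbits. They are exactly the orbits whose Springer fiber is generically reduced.
\end{abstract}
\maketitle

\section{Introduction}

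\subsection{}\label{1.1}
Let $G$ be a connected complex reductive group with Lie algebra $\fg$. Let $B$ be a Borel subgroup and $\fn$ the nilradical of $\Lie B$. For a nilpotent $e\in\fg$ put $\Or:=G.e$. Let $Z$ be the centralizer of $e$ in $G$ and put $\fz:=\Lie Z$. The components of $\Or\cap\fn$ are the orbital varieties of $\Or$. The variety $\F_e$ of Borel subalgebras containing $e$ is the Springer fiber. The $B$ orbits in $\Or\cap\fn$ are in natural bijection with the $Z$ orbits in $\F_e$.

For $G=GL_n$ we write $\Or_\lambda$ for the orbit with Jordan blocks $\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$. If $\lambda_1\leq2$, the $B$ orbits in $\Or_\lambda\cap\fn$ are finite in number. A.~Melnikov classified them in \cite{M1} and described their dimensions and closures by link patterns in \cite{M2}. She also pointed out there that for $n\geq6$ no theory of Jordan--Gerstenhaber type is available on the whole of $\fn$, where the number of orbits is infinite.

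This leaves two questions. For which $\Or$ is the number of $B$ orbits in $\Or\cap\fn$ finite? On how many parameters do the orbits depend otherwise? We answer the first question for all simple Lie algebras and the second for all Jordan types in $\Sl_n$.

\subsection{}\label{1.2}
Let us recall what is known. If an algebraic group $H$ acts on a variety $X$, put $X_k:=\{x\in X\mid\dim H.x=k\}$. The number of parameters, or {\bf modality}, of the action is
$$\md(H:X):=\max_k\,(\dim X_k-k).$$
It is zero iff there are finitely many orbits. Put $\md\Or:=\md(B:\Or\cap\fn)$.

By V.~Kashin \cite{Ka}, for simple $\fg$ the group $B$ has finitely many orbits on all of $\fn$ only in types $A_1,\ldots,A_4$ and $B_2$. In any type $\md\Or=0$ if $\Or$ is regular. The same holds if $\Or$ is spherical, by the theorem of M.~Brion and E.~Vinberg \cite{Br,Vi}. By D.~Panyushev \cite{Pa} the spherical nilpotent orbits are those containing a sum of root vectors of pairwise orthogonal simple roots. In $\Sl_n$ and $\Sym_{2n}$ this means $\lambda_1\leq2$, and in $\So_n$ it means $\lambda_1\leq3$, $\lambda_2\leq2$.

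S.~Goodwin, L.~Hille and G.~R\"ohrle \cite{GHR} considered the problems of finiteness and of dense orbits for orbital varieties and solved them for the subregular orbit. Dense $B$ orbits in the orbital varieties of $\Sl_n$ were studied by L.~Fresse and A.~Melnikov \cite{FM2}. There are also algorithms which treat one action at a time, cf.~\cite{BH,La}.

\subsection{}\label{1.3}
Write a partition in the form
$$\lambda=(\lambda_1,\ldots,\lambda_r,1^m),\qquad\lambda_1\geq\cdots\geq\lambda_r\geq2.$$
Put $\mu(\lambda):=0$ if all the parts are at most $2$. Otherwise put
\begin{equation}\label{mu}
\mu(\lambda):=\sum_{1\leq s<t\leq r}\min(\lambda_s-2,\lambda_t)-r+1
+\sum_{s=2}^r\min\Big(m,\ \sum_{t=s}^r(\lambda_t-2)\Big).
\end{equation}
Our first main result, Theorem \ref{4.5}, is that for every $\lambda$
$$\md\Or_\lambda=\mu(\lambda).$$
Moreover, in some orbital variety of $\Or_\lambda$ the generic $B$ orbits have codimension $\mu(\lambda)$. For example, $\mu(k,k)=k-3$ for $k\geq3$, and $\mu(5,3,3,1)=(3+3+1)-2+(1+1)=7$.

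It follows that the number of orbits is finite iff the Young diagram of $\lambda$ contains neither $(4,2)$ nor $(3,3,1)$. The orbits depend on exactly one parameter iff $\lambda$ is one of
$$(a,2,1^m)\ (a\geq4),\quad(3,3,1^m)\ (m\geq1),\quad(4,3),\quad(4,4),\quad(3,3,2),\quad(3,3,3).$$

Maximizing over $\lambda$ we get in \ref{4.6}, as a by-product, that $B$ has modality $\lfloor n(n+6)/12\rfloor-(n-1)$ on $\fn$. This is the counterpart over $\Co$ of G.~Higman's question \cite{Hi} on the growth of the class number of the finite unitriangular group. For that group the exponent $\lfloor n(n+6)/12\rfloor$ is a lower bound due to A.~Vera-L\'opez and J.~M.~Arregi, which M.~Y.~Lim conjectured to be sharp (cf.~\cite{Li}). An upper bound is given in \cite{So}.

\subsection{}\label{1.4}
Now let $\fg$ be any simple Lie algebra, where $\So_n$ is taken with $n\geq7$. Our second main result, Theorem \ref{5.6}, is that $\md\Or=0$ exactly in the following cases:
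\begin{itemize}
\item[(a)] $\Or$ is regular or spherical;
\item[(b)] $\fg$ is classical and the Jordan type is a hook $(a,1^k)$;
\item[(c)] $\fg=\Sl_n$ and the Jordan type is $(3,2^k,1^l)$ or $(3,3)$;
\item[(d)] $\fg=\Sym_{2n}$ and the Jordan type is $(3,3,1^{2n-6})$;
\item[(e)] $\fg=\So_8$ and the Jordan type is $(4,4)$;
\item[(f)] $\fg$ is of type $F_4$ and $\Or$ has Bala--Carter label $\widetilde A_2$.
\end{itemize}
For every other orbit we construct an orbital variety without a dense $B$ orbit. So finiteness is equivalent to the existence of a dense orbit in each orbital variety, and hence to the generic reducedness of the Springer fiber. For $\Sl_n$ the list of types with the dense orbit property goes back to \cite{FM2}. It is the transpose of the list in \cite{FM1} of types for which all components of $\F_e$ are smooth.

\subsection{}\label{1.5}
Both results come from two bounds proved in Section 3 for an arbitrary reductive group. The lower bound uses even gradings in which $e$ has degree $2$. It is essential to allow gradings in which $\fz$ has elements of negative degree.

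For the upper bound we contract $\F_e$ to finitely many points by a one-parameter subgroup and linearize the action at each of them. Such decompositions of $\F_e$ go back to N.~Spaltenstein \cite{Sp} and to C.~De~Concini, G.~Lusztig and C.~Procesi \cite{DLP}. The normal space at a fixed point is then estimated by $\Sl_2$ theory. In $\Gl_n$ this is a count over pairs of Jordan blocks; a count over pairs of blocks, made for supercharacters, also appears in \cite{Li}. Blocks of size one need a separate argument, which produces the last sum in \eqref{mu}.

Section 4 treats $\Gl_n$ and Section 5 contains the classification. Outside type $A$ we do not determine the exact value of $\md\Or$ when it is positive. An index of notation follows Section 5.

\section{Modality and Springer fibers}

\subsection{}\label{2.1}
We collect some standard properties of modality. Part (iii) is a form of V.~Pyasetskii's duality \cite{Py}.

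\begin{lem}
Let $H$ act on a variety $X$.
\begin{itemize}
\item[(i)] $\md(H:X)=\dim\{(x,y)\in X\times\Lie H\mid y\in\Lie H_x\}-\dim H$.
\item[(ii)] Let $K_i\subset H$ be finitely many closed subgroups and $A_i\subset X$ locally closed $K_i$-stable subsets with $X=\bigcup H.A_i$. Then $\md(H:X)\leq\max_i\md(K_i:A_i)$. In particular, passing to a subgroup does not decrease modality.
\item[(iii)] For $H$-modules $N_1,N_2$ one has $\md(H:N_1\oplus N_2)=\md(H:N_1\oplus N_2^*)$.
\item[(iv)] The modality of a torus on a module $N$ is $\dim N$ minus the rank of the set of weights.
\item[(v)] If $H'\times H''$ acts on $N'\oplus N''$, preserving the summands, and $H''$ is trivial on $N'$, then the modality is at most $\md(H':N')+\md(H'':N'')$.
\end{itemize}
\end{lem}
\begin{proof}
For (i) project to $X$. For (iii) project the variety in (i) to $\Lie H$ and note that an operator and its transpose have kernels of equal dimension. For (iv) partition $N$ according to the set of nonzero coordinates. For (v) note that the orbit of $(x',x'')$ has dimension at least $\dim H'.x'+\dim H''.x''$.

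To prove (ii), let $Y$ be the set of points of $A_i\cap X_k$ whose $K_i$ orbit has dimension $j$. The nonempty fibers of $H\times Y\to X$ have dimension at least $\dim H-k+j$. Hence $\dim H.Y-k\leq\dim Y-j\leq\md(K_i:A_i)$. Finitely many sets $H.Y$ cover $X_k$.
\end{proof}

\subsection{}\label{2.2}
Let $K\subset G$ be a closed subgroup with Lie algebra $\fk$, and let $A\subset\fg$ be a $K$-stable affine subspace containing $e$. The stabilizer $K_e$ acts on the normal space $N:=T_eA/[\fk,e]$. Put
$$I:=\{(x,y)\in A\times\fk\mid[y,x]=0\}.$$
Let $A^\circ$ be obtained from $A$ by removing the images of those components of $I$ whose dimension exceeds $\dim_{(e,0)}I$.

\begin{lem}
The set $A^\circ$ is a $K$-stable open neighborhood of $e$ in $A$, and $\md(K:A^\circ)\leq\md(K_e:N)$.
\end{lem}
\begin{proof}
A component of $I$ is stable under scaling of $y$. So its image in $A$ is its intersection with $A\times\{0\}$, which is closed. This gives the first statement. By Lemma \ref{2.1}(i) one has $\md(K:A^\circ)\leq\dim_{(e,0)}I-\dim K$.

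Writing $x=e+v$, the equation of $I$ becomes $[y,e]+[y,v]=0$. Its linear part is $[y,e]=0$, and modulo $[\fk,e]$ it is homogeneous of degree two. Thus the tangent cone of $I$ at $(e,0)$ is contained in
$$\{(v,y)\mid[y,e]=0,\ [y,v]\in[\fk,e]\}.$$
Again by Lemma \ref{2.1}(i) this set has dimension $\dim[\fk,e]+\dim K_e+\md(K_e:N)$, which is $\dim K+\md(K_e:N)$.
\end{proof}

\subsection{}\label{2.3}
By the results of Spaltenstein and Steinberg (cf.~\cite{Sp}), $\Or\cap\fn$ has pure dimension $\frac12\dim\Or$ and $\F_e$ has pure dimension
$$d:=\tfrac12(\dim\fz-\rk\fg)=\dim\fn-\tfrac12\dim\Or.$$
Let $\X$ be the variety of pairs $(x,\fb)$ where $\fb$ is a Borel subalgebra and $x\in\Or\cap\fb$. Then $\X=G\times^B(\Or\cap\fn)=G\times^Z\F_e$. Hence
$$\md\Or=\md(G:\X)=\md(Z:\F_e),$$
and corresponding orbits in the three varieties have the same codimension. The components of $\X$ correspond to the orbital varieties, and they are the $G$-saturations of the components of $\F_e$.

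Give $\F_e$ the scheme structure of the fiber of $G\times^B\fn\to\fg$ over $e$.

\begin{lem}
The scheme $\F_e$ is generically reduced iff every orbital variety of $\Or$ has a dense $B$ orbit.
\end{lem}
\begin{proof}
Use a nondegenerate invariant form on $\fg$. The tangent space of $\F_e$ at $\fb$ is
$$\{\xi\in\fg\mid[\xi,e]\in\fb^\perp\}/\fb=[\fb,e]^\perp/\fb.$$
Its dimension is $\dim\fn-\dim[\fb,e]$, that is $d$ plus the codimension of the orbit of $(e,\fb)$ in $\X$. So the scheme is smooth at $\fb$ iff this orbit is open.
\end{proof}

\section{Two bounds for the modality}

\subsection{}\label{3.1}
We call $(\fl,\gamma)$ an {\bf even pair} for $e$ if $\fl$ is a Levi subalgebra containing $e$ and $\gamma\in\fl$ is a semisimple element such that $[\gamma,e]=2e$ and all eigenvalues of $\operatorname{ad}\gamma$ on $\fl$ are even integers. Let $\fl(j)$ be the eigenspaces, with the obvious meaning of $\fl(\leq0)$ and so on. Let $\cen\fl$ be the center of $\fl$. Put
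$$\kappa(\fl,\gamma):=\tfrac12\big(\dim(\fz\cap\fl)-\rk\fg\big)-\dim\big(\fz\cap\fl(\leq0)\big)+\dim\cen\fl.$$
This number is additive over the simple factors of $\fl$.

\begin{prop}
For every even pair there is an orbital variety of $\Or$ whose generic $B$ orbits have codimension at least $\kappa(\fl,\gamma)$. In particular $\md\Or\geq\kappa(\fl,\gamma)$.
\end{prop}
\begin{proof}
Write $\fg=\fv^-\oplus\fl\oplus\fv^+$, where $\fl\oplus\fv^\pm$ are opposite parabolic subalgebras. Then
$$\fg=\big(\fv^-\oplus\fl(<0)\big)\oplus\fl(0)\oplus\big(\fl(>0)\oplus\fv^+\big)$$
is a decomposition of the same kind, with Levi part $\fl(0)$. Since $\fz$ is stable under $\gamma$ and $\cen\fl$, it splits accordingly as $\fz^-\oplus\fz^0\oplus\fz^+$.

The map $\operatorname{ad}e:\fl(\geq0)\to\fl(\geq2)$ has kernel $\fz\cap\fl(\geq0)$, and its cokernel is dual to $\fz\cap\fl(<0)$. Hence
\begin{equation}\label{lzero}
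\dim\fl(0)=\dim(\fz\cap\fl)-2\dim(\fz\cap\fl(<0)).
\end{equation}
The $\fl$-modules $\fv^\pm$ are dual, so $\dim(\fz\cap\fv^+)=\dim(\fz\cap\fv^-)$. Therefore $\dim\fz=\dim\fl(0)+2\dim\fz^-$.

Let $Y$ be the variety of Borel subalgebras of $\fl(\geq0)\oplus\fv^+$. Then $Y\subset\F_e$ and $\dim Y=\frac12(\dim\fl(0)-\rk\fg)$, so that $d=\dim Y+\dim\fz^-$. The map $\exp(\fz^-)\times Y\to\F_e$ is injective, because $\fz^-$ lies in the opposite nilradical. Thus its image is dense in a component of $\F_e$.

Every $\fb\in Y$ contains $\fz^+\oplus\cen\fl$. So its $Z$ orbit has dimension at most $\dim\fz^-+\dim\fz^0-\dim\cen\fl$, and codimension at least $\dim Y-\dim\fz^0+\dim\cen\fl$. By \eqref{lzero} this is $\kappa(\fl,\gamma)$. It remains to apply \ref{2.3}.
\end{proof}

\subsection{}\label{3.2}
In the rest of this section $e$ is a regular nilpotent element of a Levi subalgebra $\fm$. Choose a maximal torus $T$ so that $e$ is the sum of the simple root vectors of $\fm$. Let $h$ be the sum of the positive coroots of $\fm$. Then $e$ and $h$ belong to an $\Sl_2$-triple in $\fm$.

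Let $S\subset T$ be the torus with Lie algebra $\fs:=\cen\fm$, and let $\fg=\bigoplus\fg_\alpha$ be the decomposition into $S$-weight spaces. One has $\fg_0=\fm$, and each $\fg_\alpha$ is an $\Sl_2$-module. We denote $h$-weights by upper indices, and the simple $\Sl_2$-module of highest weight $k$ by $V(k)$.

Let $(\fl,h+\tau)$ be an even pair with $\fl\supset\fm$ and $\tau\in\fs$. For a weight $\alpha\ne0$ of $S$ in $\fl$ put
$$c_\alpha:=\#\{\text{summands }V(k)\text{ of }\fg_\alpha\text{ with }k>|\alpha(\tau)|\}-c'_\alpha,$$
where $c'_\alpha$ is the number of summands $V(0)$ if $\alpha(\tau)=0$, and $c'_\alpha=0$ otherwise.

\begin{lem}
One has $\kappa(\fl,h+\tau)=\sum c_\alpha-(\dim\fs-\dim\cen\fl)$, where the sum contains one term for each pair $\pm\alpha$ of nonzero weights of $S$ in $\fl$.
\end{lem}
\begin{proof}
The space $\fz\cap\fm$ has dimension $\rk\fg$, and its part of degree $\leq0$ is $\fs$. A summand $V(k)\subset\fg_\alpha$ and its dual in $\fg_{-\alpha}$ contribute two vectors to $\fz$, of degrees $k\pm\alpha(\tau)$. The number of these degrees which are $\leq0$ is $0$ if $k>|\alpha(\tau)|$, is $2$ if $k=\alpha(\tau)=0$, and is $1$ otherwise.
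\end{proof}

\begin{ex}
For $a\geq b\geq1$ with $a\geq2$ put $g(a,b)=g(b,a):=\min(a-2,b)$. The highest weights of $V(a-1)\otimes V(b-1)$ are $a-b,a-b+2,\ldots,a+b-2$. If $\fg_\alpha$ is this module then $\alpha(\tau)\equiv a-b\pmod 2$. If in addition $|\alpha(\tau)|\leq1$, then $c_\alpha=g(a,b)$.
\end{ex}

\subsection{}\label{3.3}
Choose a cocharacter $\rho$ of $S$ on which no nonzero weight $\alpha$ vanishes, and write $\alpha>0$ if $\alpha(\rho)>0$. For a large integer $p$ the cocharacter $\theta:=ph+\rho$ of $T$ is regular. The sums of its weight spaces of weight $>0$ and of weight $>2p$ are respectively
$$\fu:=\fg^{\geq1}\oplus\bigoplus_{\alpha>0}\fg_\alpha^0,\qquad
\fr:=\fg^{\geq3}\oplus\bigoplus_{\alpha>0}\fg_\alpha^2.$$
The group $U:=\exp\fu$ is a maximal unipotent subgroup. One has $[\fu,e]=\fr$. Orbits of unipotent groups are closed, so $U.e=e+\fr$.

Let $\W$ be the finite set of $T$-stable elements of $\F_e$. For $\fb\in\W$ let $B_\fb$ be the corresponding Borel subgroup and put $A_\fb:=e+(\fr\cap\fb)$.

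By the Bruhat decomposition any $\fb'\in\F_e$ has the form $u.\fb$, where $u\in U$ and $\fb$ is a uniquely determined $T$-stable Borel subalgebra. We call $\fb$ the {\bf limit} of $\fb'$. Since $u^{-1}.e\in(e+\fr)\cap\fb$, we get $\fb\in\W$, and $(e,\fb')$ is conjugate to a point of $A_\fb\times\{\fb\}$. Call a subset $\W'\subset\W$ {\bf sufficient} if each $Z$ orbit in $\F_e$ contains a point with limit in $\W'$. Put
$$N_\fb:=(\fr\cap\fb)/[e,\fu\cap\fb],\qquad
\widetilde N_\fb:=(\fg^{\geq2}\cap\fb)/[e,\fg^{\geq0}\cap\fb].$$
Let $P$ be the parabolic subgroup with Lie algebra $\fg^{\geq0}$.

\begin{prop}
Let $\W'$ be sufficient. For each $\fb\in\W'$ choose either a closed subgroup of $Z\cap B_\fb\cap SU$ acting on $N_\fb$, or a closed subgroup of $Z\cap B_\fb\cap P$ acting on $\widetilde N_\fb$. Then $\md\Or$ is at most the largest modality of the chosen actions.
\end{prop}
\begin{proof}
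Apply Lemma \ref{2.2} with $K=B_\fb\cap SU$ and $A=A_\fb$ in the first case, and with $K=B_\fb\cap P$ and $A=\fg^{\geq2}\cap\fb$ in the second. The normal spaces are $N_\fb$ and $\widetilde N_\fb$, and the chosen group is a subgroup of $K_e$. So $\md(K:A^\circ)$ is at most the modality of the chosen action.

The variety $I$ is stable under $(x,y)\mapsto(c^{-2p}\theta(c).x,\ \theta(c).y)$ for $c\in\Co^*$. Hence $A^\circ$ is stable under $x\mapsto c^{-2p}\theta(c).x$. This action contracts $A_\fb$ to $e$, so $A_\fb\subset A^\circ$. Thus the sets $(A^\circ\cap\Or)\times\{\fb\}$ with $\fb\in\W'$ meet every $G$ orbit of $\X$, and Lemma \ref{2.1}(ii) applies.
\end{proof}

The torus $S$ is always an allowed choice. The space $\widetilde N_\fb$ will be needed only in \ref{5.2}.

\subsection{}\label{3.4}
Fix $\fb\in\W$. For $\alpha>0$ let $N_\fb(\alpha)$ be the part of $N_\fb$ of $S$-weights $\pm\alpha$. Let $\nu_\alpha$ be the number of summands $V(k)$ of $\fg_\alpha$ with $k\geq2$, and put $a_j:=\dim(\fg_\alpha^j\cap\fb)$.

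\begin{lem}
The weight $0$ does not occur in $N_\fb$. For $\alpha>0$ one has $\dim N_\fb(\alpha)\leq\nu_\alpha$. If equality holds, then
$$\fz\cap\fg_{-\alpha}^2\subset\fb\qquad\text{and}\qquad\dim(\fz\cap\fg_\alpha^0\cap\fb)=a_0-a_{-2}.$$
\end{lem}
\begin{proof}
The only Borel subalgebra of $\fm$ containing $e$ is $\fm^{\geq0}$. So $\fb\cap\fm=\fm^{\geq0}$, and the first statement follows from $[e,\fm^{\geq1}]=\fm^{\geq3}$.

Put $L:=\fg_\alpha\cap\fb$ and $M:=\fg_{-\alpha}\cap\fb$. Exactly one of two opposite root spaces lies in $\fb$, so $M$ is the annihilator of $L$. In particular $\dim M^j=\dim\fg_\alpha^j-a_{-j}$. The space $N_\fb(\alpha)$ is the sum of the cokernels of
$$\operatorname{ad}e:L^{\geq0}\to L^{\geq2},\qquad\operatorname{ad}e:M^{\geq1}\to M^{\geq3}.$$
These have dimensions $\dim(\fz\cap L)-a_0-a_1$ and $\dim(\fz\cap M^{\geq1})-\dim M^1-\dim M^2$. Let $z_1$ be the number of summands $V(1)$ of $\fg_\alpha$. Since $\dim\fg_\alpha^1+\dim\fg_\alpha^2=z_1+\nu_\alpha$, we get
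\begin{align*}
\dim N_\fb(\alpha)={}&\big[\dim(\fz\cap L^{\geq2})+\dim(\fz\cap M^{\geq2})-\nu_\alpha\big]\\
&+\big[\dim(\fz\cap L^0)-(a_0-a_{-2})\big]\\
&+\big[\dim(\fz\cap L^1)+\dim(\fz\cap M^1)-z_1-(a_1-a_{-1})\big].
\end{align*}
The first bracket is at most $\nu_\alpha$, and equality forces $\fz\cap\fg_{-\alpha}^{\geq2}\subset\fb$. The second is nonpositive, since $\operatorname{ad}e$ is injective on $L^{-2}$ and $[e,L^{-2}]$ meets $\fz\cap L^0$ trivially.

It remains to show that the third bracket is nonpositive. The map $\operatorname{ad}e:\fg^{-1}\to\fg^1$ is bijective. Define a pairing of $\fg_\alpha^1$ with $\fg_{-\alpha}^1$ by $\langle x,y\rangle:=((\operatorname{ad}e)^{-1}x,y)$. It vanishes on $[e,L^{-1}]\times M^1$, so its rank on $L^1\times M^1$ is at most $a_1-a_{-1}$. On the other hand it is nondegenerate on the $z_1$-dimensional spaces $\fz\cap\fg_{\pm\alpha}^1$. Hence its rank on $(\fz\cap L^1)\times(\fz\cap M^1)$ is at least $\dim(\fz\cap L^1)+\dim(\fz\cap M^1)-z_1$. Comparing the two estimates completes the proof.
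\end{proof}

\section{$B$ orbits of a given Jordan type}

\subsection{}\label{4.1}
In this section $G=GL(V)$ and $e$ has Jordan type $\lambda=(\lambda_1,\ldots,\lambda_r,1^m)$ as in \ref{1.3}. Write $V=\bigoplus_{s=1}^{r+m}V_s$, where $V_s$ has a basis $v_{s,1},\ldots,v_{s,\lambda_s}$ with
$$ev_{s,k}=v_{s,k-1}\quad(v_{s,0}=0),\qquad hv_{s,k}=(\lambda_s+1-2k)v_{s,k}.$$
Then $e$ is regular in $\fm=\bigoplus\Gl(V_s)$. The torus $S$ acts on $V_s$ by a character $\epsilon_s$, and $\fg_{\epsilon_s-\epsilon_t}=\Hom(V_t,V_s)$. Choose $\rho$ so that $\epsilon_s-\epsilon_t>0$ for $s<t$.

An element $\fb\in\W$ is a total order $\prec$ on the basis such that $v_{s,1}\prec v_{s,2}\prec\cdots$ for each $s$. The matrix unit $v\mapsto v'$ lies in $\fb$ iff $v'\preceq v$. If we put the basis vectors on a line in this order and join $v_{s,k}$ to $v_{s,k+1}$ by an arc, then for $\lambda_1\leq2$ we obtain the link patterns of \cite{M2}.

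Let $\W'$ be the set of orders in which $v_{s,1}\prec v_{t,1}$ whenever $s<t$ and $\lambda_s=\lambda_t$.

\begin{lem}
The set $\W'$ is sufficient.
\end{lem}
\begin{proof}
Let $a$ be a part of $\lambda$. When the basis is sorted by $\theta$-weight, the vectors $v_{s,1}$ with $\lambda_s=a$ are consecutive. Let $V''$ be spanned by the basis vectors of larger weight than all of them, and let $V'$ be spanned by $V''$ and these vectors. The group $U$ preserves $V'$ and $V''$. On $R_a:=V'/V''$ it preserves the standard flag, given by listing the $v_{s,1}$ with increasing $s$.

The centralizer of $e$ and $h$ also preserves $V'$ and $V''$, and it is isomorphic to $\prod_aGL(R_a)$. So each $Z$ orbit in $\F_e$ contains a flag which induces the standard flag on every $R_a$. Its limit is a $U$-translate of it and has the same property. This means that the limit lies in $\W'$.
\end{proof}

Fix $\fb\in\W'$. Put $W:=\bigoplus_{s>r}V_s$, with basis $w_i:=v_{r+i,1}$ for $1\leq i\leq m$. Let $B_W\subset GL(W)$ be the upper-triangular group, and let $S'\subset S$ be the torus scaling $V_1,\ldots,V_r$. Since $w_1\prec\cdots\prec w_m$, one has $S'\times B_W\subset Z\cap B_\fb\cap SU$.

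Write $N_\fb=N'\oplus N''$. Here $N'$ comes from the spaces $\Hom(V_t,V_s)$ with $s,t\leq r$, and $N''$ comes from $\Hom(W,V_s)$ and $\Hom(V_s,W)$ with $s\leq r$. The algebra $\Gl(W)$ has $h$-weight $0$ and contributes nothing.

\subsection{}\label{4.2}
We first estimate $N'$.

\begin{lem}
If $\lambda_1\geq3$, then $\md(S':N')\leq\sum_{s<t\leq r}g(\lambda_s,\lambda_t)-r+1$.
\end{lem}
\begin{proof}
Let $\alpha=\epsilon_s-\epsilon_t$ with $s<t\leq r$. We claim that $\dim N_\fb(\alpha)\leq g(\lambda_s,\lambda_t)$. If $\lambda_s>\lambda_t$, then $\nu_\alpha=g(\lambda_s,\lambda_t)$ and the claim is Lemma \ref{3.4}.

If $\lambda_s=\lambda_t=a$, then $\nu_\alpha=a-1$, and we must exclude equality in that lemma. Assume that equality holds. Each of the spaces $\fz\cap\fg_{-\alpha}^2$ and $\fz\cap\fg_\alpha^0$ is a line, spanned by the sum of all matrix units of the corresponding weight. So the first condition of the lemma gives $\fg_{-\alpha}^2\subset\fb$, that is $a_{-2}=0$. Since $v_{s,1}\prec v_{t,1}$, one has $a_0\geq1$. The second condition now gives $a_0=1$ and $\fz\cap\fg_\alpha^0\subset\fb$. But this inclusion implies $\fg_\alpha^0\subset\fb$, so $a_0=a\geq2$. This contradiction proves the claim.

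Consider the graph on $\{1,\ldots,r\}$ with $\dim N_\fb(\epsilon_s-\epsilon_t)$ edges between $s$ and $t$. By Lemma \ref{2.1}(iv), $\md(S':N')$ is its first Betti number. This number does not decrease when edges are added. The graph with $g(\lambda_s,\lambda_t)$ edges between $s$ and $t$ is connected, since $\lambda_1\geq3$, and the lemma follows.
\end{proof}

\subsection{}\label{4.3}
For $s\leq r$ let $W_{s,k}$ be the span of those $w_i$ which precede $v_{s,k}$. These subspaces are $B_W$-stable and increase with $k$.

\begin{lem}
As a $B_W$-module, $N''$ is the direct sum over $s\leq r$ of
$$\bigoplus_{1\leq k\leq(\lambda_s-1)/2}(W_{s,k+1}/W_{s,k})^*\ \oplus
\bigoplus_{(\lambda_s+2)/2\leq k<\lambda_s}W_{s,k+1}/W_{s,k}.$$
For each $s$ there are $\lambda_s-2$ summands, with distinct values of $k$.
\end{lem}
\begin{proof}
One has $\fb\cap\Hom(W,\Co v_{s,k})=(W/W_{s,k})^*$. This space has positive $S$-weights and $h$-weight $\lambda_s+1-2k$, so it contributes to $\fr$ when $\lambda_s+1-2k\geq2$. The image of $\operatorname{ad}e$ in it is $(W/W_{s,k+1})^*$.

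Similarly $\fb\cap\Hom(\Co v_{s,k+1},W)=W_{s,k+1}$ has negative $S$-weights and $h$-weight $2k+1-\lambda_s$. It contributes to $\fr$ when this weight is at least $3$, and the image of $\operatorname{ad}e$ in it is $W_{s,k}$. Exactly one $k$ with $1\leq k<\lambda_s$ belongs to neither range.
\end{proof}

\subsection{}\label{4.4}
We now obtain the last term of \eqref{mu}.

\begin{lem}
One has $\md(B_W:N'')\leq\sum_{s=2}^r\min\big(m,\sum_{t=s}^r(\lambda_t-2)\big)$.
\end{lem}
\begin{proof}
By Lemma \ref{2.1}(iii) we may assume that all summands in Lemma \ref{4.3} are of the form $(W_{s,k+1}/W_{s,k})^*$. An element $x\in N''$ is then a matrix with $m$ rows and one column for each summand. Each column is supported on a prescribed interval of $\{1,\ldots,m\}$. Block $s$ has $\lambda_s-2$ columns, and their intervals are disjoint.

Let $E_i$ be the space of possible $i$-th rows. Its coordinates are the columns whose interval contains $i$, at most one from each block. Let $E_i^{\sigma}$ be spanned by the coordinates from the blocks $s\leq\sigma$, so that $\dim E_i^\sigma\leq\sigma$. Let $x_i\in E_i$ be the $i$-th row of $x$, and let $D_i\subset E_i$ be spanned by the projections of the rows $x_1,\ldots,x_{i-1}$. Put
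$$\sigma(i):=\min\{\sigma\geq0\mid x_i\in D_i+E_i^\sigma\}.$$

A matrix unit of $\Lie B_W$ acts, up to sign, by projecting a row $i'\leq i$ to $E_i$ and placing the result in row $i$. So the tangent space of the orbit of $x$ is $\bigoplus_i(D_i+\Co x_i)$. Its dimension is $\sum_i\dim D_i+\#\{i\mid\sigma(i)>0\}$. Choosing the rows one after another, we see that the matrices with prescribed values of all $\dim D_i$ and $\sigma(i)$ form a constructible set of dimension at most $\sum_i(\dim D_i+\sigma(i))$. Hence the modality is at most the maximum over $x$ of
$$\sum_{\sigma(i)>0}(\sigma(i)-1)=\sum_{s=2}^r\#\{i\mid\sigma(i)\geq s\}.$$

Consider the submatrix of $x$ formed by the columns of the blocks $s,\ldots,r$. If $\sigma(i)\geq s$, its $i$-th row is not a linear combination of the preceding rows. So $\#\{i\mid\sigma(i)\geq s\}$ is at most the rank of this submatrix, which has $m$ rows and $\sum_{t=s}^r(\lambda_t-2)$ columns.
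\end{proof}

\subsection{}\label{4.5}
It remains to find an even pair attaining these estimates.

\begin{thm}
For every partition $\lambda$ one has $\md\Or_\lambda=\mu(\lambda)$, where $\mu(\lambda)$ is defined in \ref{1.3}. There is an orbital variety of $\Or_\lambda$ whose generic $B$ orbits have codimension $\mu(\lambda)$.
\end{thm}
\begin{proof}
If $\lambda_1\leq2$ the orbit is spherical and there is nothing to prove. Let $\lambda_1\geq3$. Proposition \ref{3.3} and Lemmas \ref{2.1}(v), \ref{4.1}, \ref{4.2} and \ref{4.4} give $\md\Or_\lambda\leq\mu(\lambda)$. By Proposition \ref{3.1} it is enough to construct an even pair with $\kappa=\mu(\lambda)$.

For $s\leq r$ let $\tau$ act on $V_s$ by $\tau_s=0$ if $\lambda_s$ is odd and by $\tau_s=1$ if $\lambda_s$ is even. Put
$$J_s:=\{j\in2\mathbb Z\mid|j-\tau_s|<\lambda_s-1\}.$$
Then $|J_s|=\lambda_s-2$ and $J_1\supset\cdots\supset J_r$. Consider the diagram with cells $(s,j)$, $j\in J_s$, where $s$ is the row. Let $u_j$ be the length of column $j$. Mark $m':=\min(m,\sum_s|J_s|)$ cells, filling the rows in the order $r,r-1,\ldots,1$. In column $j$ the marked cells are the last $k_j$ ones, for some $k_j$.

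To each marked cell $(s,j)$ assign its own block of size one, and let $\tau$ act on that block by $j$. Let $V'$ be the sum of $V_1,\ldots,V_r$ and these $m'$ blocks. Let $\tau$ be zero on the other blocks and put $\fl:=\Gl(V')\oplus\Gl_1^{\,m-m'}$. Then $(\fl,h+\tau)$ is an even pair and $\dim\fs-\dim\cen\fl=r+m'-1$.

We compute $\kappa$ by Lemma \ref{3.2}. A pair $s<t\leq r$ contributes $g(\lambda_s,\lambda_t)$. A block $s\leq r$ and a block of size one assigned to column $j$ contribute $1$ if $j\in J_s$, and $0$ otherwise. Two blocks of size one contribute $-1$ if they are assigned to the same column, and $0$ otherwise. Thus
$$\kappa=\sum_{s<t\leq r}g(\lambda_s,\lambda_t)-r+1+\sum_j\Big(k_ju_j-\binom{k_j}2-k_j\Big).$$
The $j$-th term of the last sum equals $\sum_{i=1}^{k_j}(u_j-i)$. So the last sum is the sum of $s-1$ over all marked cells $(s,j)$. The number of marked cells in the rows $s,\ldots,r$ is $\min(m,\sum_{t=s}^r(\lambda_t-2))$. Adding these numbers for $s=2,\ldots,r$ gives $\kappa=\mu(\lambda)$.
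\end{proof}

Let us verify the lists in \ref{1.3}. Hooks have $\mu=0$. If $\lambda_1\geq4$, then $\mu(\lambda)\geq r-1$, and for $r=2$ one has $\mu(\lambda)=g(\lambda_1,\lambda_2)-1+\min(m,\lambda_2-2)$. If $\lambda=(3^a,2^b,1^m)$ with $a\geq1$, then
$$\mu(\lambda)=\binom{a-1}2+(a-1)b+\sum_{i=1}^{a-1}\min(m,i).$$
The cases $\mu=0$ and $\mu=1$ are read off from these expressions. In particular $\mu(\lambda)=0$ exactly for the types in (a), (b), (c) of \ref{1.4}.

\subsection{}\label{4.6}
The modality on $\fn$ is the maximum of $\mu(\lambda)$ over the partitions of $n$.

\begin{cor}
For $G=GL_n$ one has $\md(B:\fn)=\lfloor(n^2-6n+12)/12\rfloor$.
\end{cor}
\begin{proof}
Let $n=6k+i$ with $0\leq i\leq5$. For $k=0$ both sides are zero. For $k\geq1$ one has $\mu(4^k,2^k)=3k^2-3k+1$, and adjoining a part $i\geq1$ increases $\mu$ by $ik-1$. This gives the stated value.

For the upper bound let $\lambda_1\geq3$ and use the even pair of \ref{4.5}. Let $d_j$ be the multiplicity of the eigenvalue $2j$ of $h+\tau$ on $V'$, and put $n':=\sum d_j$, so that $3\leq n'\leq n$. The kernel of $\operatorname{ad}e$ on the degree zero part of $\Gl(V')$ has dimension at least $\sum d_j^2-\sum d_jd_{j+1}$. The expression for $\kappa$ at the end of the proof of Proposition \ref{3.1} therefore gives
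$$\mu(\lambda)\leq Q-\frac{n'}2+1,\qquad Q:=\sum d_jd_{j+1}-\frac12\sum d_j^2.$$
It is enough to show that $Q\leq n'^2/12$.

Maximize $Q$ over nonnegative real sequences of a fixed length with sum $n'$. Closing a gap in the support does not decrease $Q$, so we may assume that the support of a maximizer is $\{1,\ldots,l\}$. On the support $d_{j-1}-d_j+d_{j+1}$ is a constant $c$. Hence $d_{j-1}+d_{j+2}=2c$ for $1\leq j<l$. If $l\geq6$, the cases $j=1$ and $j=4$ give $d_6=0$, which is impossible. So $l\leq5$, and $Q$ agrees with the same quadratic form with indices modulo $6$. That form has eigenvalue $\frac12$ on the constant vectors, and its other eigenvalues $\cos(\pi j/3)-\frac12$, $1\leq j\leq5$, are nonpositive. Thus $Q\leq\frac12\cdot n'^2/6$.
\end{proof}

\section{Nilpotent orbits with finitely many $B$ orbits in $\fn$}

\subsection{}\label{5.1}
In this section $\fg$ is simple. We use the classification of nilpotent orbits by partitions and by Bala--Carter labels \cite{CM}.

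Let $\fg$ be symplectic or orthogonal. An element $e$ is regular in a Levi subalgebra iff its Jordan type has the form
$$(b_1,b_1,\ldots,b_k,b_k)\cup\delta,\qquad b_1\geq\cdots\geq b_k.$$
In the symplectic case $\delta$ is empty or is $(a)$ with $a$ even. In the orthogonal case $\delta$ is empty, or $(a)$ with $a$ odd, or $(a,1)$ with $a\geq3$ odd. The Levi subalgebra $\fm$ is the sum of the $\Gl_{b_i}$ and a classical algebra of size $|\delta|$. Let $\epsilon_1,\ldots,\epsilon_k$ be the usual characters of $S$. Up to the sign of the weight, the nonzero weight spaces are
\begin{gather*}
\fg_{\epsilon_i\pm\epsilon_j}=V(b_i-1)\otimes V(b_j-1),\qquad
\fg_{\epsilon_i}=\bigoplus_{a\in\delta}V(b_i-1)\otimes V(a-1),\\
\fg_{2\epsilon_i}=S^2V(b_i-1)\ \text{ for }\Sym,\qquad
\fg_{2\epsilon_i}=\Lambda^2V(b_i-1)\ \text{ for }\So.
\end{gather*}

\begin{prop}
In the cases {\rm(a)--(e)} of \ref{1.4} one has $\md\Or=0$.
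\end{prop}
\begin{proof}
Case (a) was recalled in \ref{1.2}, and $\Sl_n$ is covered by \ref{4.5}. For a symplectic or orthogonal hook all $b_i$ equal $1$. So $\nu_\alpha\leq1$ for $\alpha=\pm\epsilon_i$, and $\nu_\alpha=0$ for the other weights. By Lemma \ref{3.4} the weights of $N_\fb$, counted with multiplicity, are linearly independent for every $\fb\in\W$. Proposition \ref{3.3} applied to $S$ gives $\md\Or=0$. The two orbits in (e) are obtained from the hook $(5,1^3)$ by triality.

In case (d) write the natural module as $V_+\oplus W\oplus V_-$, where $V_\pm$ are the isotropic blocks of size $3$, of weights $\pm\epsilon_1$. Choose $\rho$ with $\epsilon_1(\rho)>\cdots>\epsilon_k(\rho)>0$. The basis vectors of $W$ are consecutive in the order of $\theta$-weights. So $W$ is identified with $(V'')^\perp/V''$, where $V''$ is spanned by the vectors of larger weight. The subspace $V''$ is isotropic and is stable under $U$ and under $Sp(W)\subset Z$.

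A self-dual complete flag induces a self-dual complete flag on $W$, and $Sp(W)$ is transitive on the latter. As in Lemma \ref{4.1}, those $\fb$ for which $B_\fb$ contains the standard Borel subgroup $B_W$ of $Sp(W)$ form a sufficient set.

For such $\fb$ one has $N_\fb=N'\oplus N''$. Here $N'=N_\fb(2\epsilon_1)$ has dimension at most $1$, since $S^2V(2)=V(4)\oplus V(0)$. The torus scaling $V_\pm$ has finitely many orbits on it. The summand $N''$ comes from $\Hom(W,V_+)\oplus\Hom(V_+,W)$. By the computation of Lemma \ref{4.3}, with a block of size $3$, it is the dual of a single subquotient of the $B_W$-module $W$. The group $B_W$ has finitely many orbits on $W$, hence on this subquotient. Lemma \ref{2.1}(iii), (v) and Proposition \ref{3.3} complete the proof.
\end{proof}

\subsection{}\label{5.2}
The remaining case of the list is exceptional.

\begin{prop}
For the orbit $\widetilde A_2$ in $F_4$ one has $\md\Or=0$.
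\end{prop}
\begin{proof}
The centralizer $\fc$ of the $\Sl_2$-triple is of type $G_2$, with Cartan subalgebra $\fs$, and
$$\fg=\Sl_2\oplus\fc\oplus(V(4)\otimes R),$$
where $R$ is the $7$-dimensional $\fc$-module. For a long root $\alpha$ of $\fc$ one has $\fg_\alpha=\fc_\alpha$ and $\nu_\alpha=0$. For a short root one has $\fg_\alpha=\fc_\alpha\oplus(V(4)\otimes R_\alpha)$ and $\nu_\alpha=1$. So $\dim N_\fb\leq3$ for all $\fb\in\W$. If $\dim N_\fb\leq2$, its weights are independent and $S$ has finitely many orbits on it.

Let $\dim N_\fb=3$, so that equality holds in Lemma \ref{3.4} for each short $\alpha>0$. As a module over $[\fm,\fm]=\Sl_3$ the space $\fg_\alpha$ is $S^2\Co^3$ or its dual. Thus $\fg_\alpha^0$ is the sum of two root spaces of $\fg$, and each of the lines $\fc_\alpha$ and $[e,\fg_\alpha^{-2}]$ projects nontrivially to both. If $a_0=1$, then neither line lies in $\fb$, so $a_{-2}=0$ and the equality condition fails. Hence $\fb$ contains one of $\fg_{\pm\alpha}^0$ and meets the other trivially.

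It follows that the solvable algebra $\fc\cap\fb$ contains $\fs$ and one root space of $\fc$ from each opposite pair. So it is the Lie algebra of a Borel subgroup $H$ of $G_2$. We let $H$ act on $\widetilde N_\fb$.

Neither $\fm$ nor the long roots contribute to $\widetilde N_\fb$. Let $\beta$ be a short root of $H$. Then $\fg_\beta^{\geq0}\subset\fb$, so $\beta$ does not contribute either. The $e$-stable space $\fg_{-\beta}\cap\fb$ lies in $\fg_{-\beta}^{\geq2}$. It contributes at most one line, of $h$-weight $2$ or $4$. If there are at most two such lines, $S$ already has finitely many orbits.

If there are three, two of them have the same $h$-weight. They are represented by $v\otimes R_{-\beta}$ and $v\otimes R_{-\beta'}$ with the same $v\in V(4)$. The difference of two distinct positive short roots of $G_2$ is a root, so we may assume that $\beta-\beta'$ is a root of $H$. Its root vector maps $R_{-\beta}$ onto $R_{-\beta'}$. Apply the corresponding root subgroup to a vector with three nonzero coordinates. The coordinate of weight $-\beta'$ becomes a nonconstant polynomial in the parameter, so it can be made zero. Thus every $H$ orbit meets a coordinate plane, and on these planes $S$ has finitely many orbits. Now apply Proposition \ref{3.3}.
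\end{proof}

\subsection{}\label{5.3}
We turn to the orbits outside the list. Call $e$ {\bf positive} if it has an even pair with $\kappa>0$.

Let $\fm$ be a minimal Levi subalgebra containing $e$, and let $h$ belong to an $\Sl_2$-triple of $e$ in $\fm$. Then $e$ is distinguished in $\fm$. So $(\fm,h)$ is an even pair and $\fz\cap\fm(\leq0)=\cen\fm$. Therefore $\kappa(\fm,h)$ is the dimension of the Springer fiber of $e$ in $\fm$. This has two consequences.
\begin{itemize}
\item[(i)] If $e$ is not regular in $\fm$, then $e$ is positive.
\item[(ii)] If $e$ lies in a Levi subalgebra and its component in one simple factor is positive, then $e$ is positive. Indeed, in the other factors we can take the pairs $(\fm,h)$, which have $\kappa\geq0$.
\end{itemize}
From now on $e$ is regular in $\fm$.

\begin{prop}
If $\fg$ is classical and $\Or$ is not in the list of \ref{1.4}, then $e$ is positive.
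\end{prop}
\begin{proof}
For $\Sl_n$ this was shown in \ref{4.5}. In the other cases we use the notation of \ref{5.1}. Since the type is not a hook, $b_1\geq2$. Choose $\epsilon_i(\tau)\in\{0,1\}$ so that all eigenvalues of $h+\tau$ on the natural module are odd for $\Sym$ and even for $\So$. The highest weights of $S^2V(b-1)$ are $2b-2,2b-6,\ldots$, and those of $\Lambda^2V(b-1)$ are $2b-4,2b-8,\ldots$. Hence
$$c_{2\epsilon_i}=\lfloor b_i/2\rfloor\ \text{ for }\Sym,\qquad
c_{2\epsilon_i}=\lfloor(b_i-1)/2\rfloor\ \text{ for }\So.$$
Let $\fl_j$ be the Levi subalgebra whose classical factor contains $\delta$ and the first $j$ pairs of blocks, the other factors being the $\Gl_{b_i}$ with $i>j$. Put $\kappa_j:=\kappa(\fl_j,h+\tau)$. By Lemma \ref{3.2},
\begin{align*}
\kappa_1&=c_{2\epsilon_1}+\sum_{a\in\delta}g(a,b_1)-1,\\
\kappa_2&=c_{2\epsilon_1}+c_{2\epsilon_2}+c_{\epsilon_1-\epsilon_2}+c_{\epsilon_1+\epsilon_2}-2
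\qquad\text{if }\delta=\emptyset,\ k\geq2.
\end{align*}

Let $b_1=2$. If $\delta$ has a part $a\geq4$, then $g(a,2)=2$ and $\kappa_1>0$. Otherwise $\Or$ is spherical.

Let $b_1\geq3$. Then $c_{2\epsilon_1}\geq1$ and $g(a,b_1)\geq1$ for every $a$. So $\kappa_1>0$ unless $\delta=\emptyset$ and $c_{2\epsilon_1}=1$. We are left with $\delta=\emptyset$, where $b_1=3$ for $\Sym$ and $b_1\in\{3,4\}$ for $\So$.

In the symplectic case either the type is (d), or $b_2\in\{2,3\}$. In the latter case all four terms $c_\alpha$ equal $1$, and $\kappa_2=2$.

In the orthogonal case $k=1$ gives (e), since $\So_6$ is excluded. Let $k\geq2$. Then $c_{\epsilon_1\pm\epsilon_2}=g(b_1,b_2)\geq1$, except for the sign $+$ when $b_1=4$ and $b_2$ is even. In that case $(\epsilon_1+\epsilon_2)(\tau)=2$ and the weight space contains $V(4)$, so again $c_{\epsilon_1+\epsilon_2}\geq1$. Thus $\kappa_2\geq1$.
\end{proof}

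\subsection{}\label{5.4}
In type $G_2$ an element which is regular in a proper Levi subalgebra is spherical. In the other exceptional types we begin with maximal Levi subalgebras.

\begin{lem}
If $\fg$ is of type $E$ or $F_4$ and $e$ is regular in a maximal proper Levi subalgebra, then $e$ is positive.
\end{lem}
\begin{proof}
Let $v$ be the node deleted from the Dynkin diagram and $\alpha$ the restriction of $\alpha_v$ to $S$. Put $q:=-\alpha_v(h)$. Choose $\alpha(\tau)\in\{1,2\}$ of the parity of $q$. Then $h+\tau$ is even on all simple roots, so $(\fg,h+\tau)$ is an even pair. By Lemma \ref{3.2}, $\kappa=\sum_{j\geq1}c_{j\alpha}-1$, and all $c_{j\alpha}$ are nonnegative. Hence $\kappa>0$ as soon as $\fg_\alpha$ has two summands $V(k)$ with $k\geq3$. This holds if two roots in $\fg_\alpha$ have the same $h$-weight and this weight is $\leq-3$.

In type $E$ the number $q$ is the sum of the coefficients of $h$ at the neighbors of $v$. Suppose first that $v$ is not an end node. If $v$ is the trivalent node, then $q\geq1+2+2$. Otherwise the neighbor on the side of the trivalent node has coefficient at least $6$. So for two neighbors $u,u'$ the roots $\alpha_v+\alpha_u$ and $\alpha_v+\alpha_{u'}$ have weight $2-q\leq-3$.

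If $v$ is an end node at distance $l=1,2,3,4$ from the trivalent node, then $q\geq9,10,16,27$ respectively. Take the sum of the simple roots on the path from $v$ to the trivalent node, and add either of the two other neighbors of that node. We get two roots of weight $2l+2-q\leq-4$.

In type $F_4$ the four cases are as follows.
$$\begin{array}{c|l|l|c}
\fm&\fg_\alpha&\fg_{2\alpha}&\alpha(\tau)\\ \hline
C_3&V(9)\oplus V(3)&V(0)&1\\
\widetilde A_2+A_1&V(5)\oplus V(3)\oplus V(1)&V(4)\oplus V(0)&1\\
A_2+\widetilde A_1&V(3)\oplus V(1)&V(4)\oplus V(2)\oplus V(0)&1\\
B_3&V(6)\oplus V(0)&V(6)&2
\end{array}$$
In each row $c_\alpha+c_{2\alpha}\geq2$.
\end{proof}

\subsection{}\label{5.5}
It remains to consider smaller Levi subalgebras.

\begin{lem}
Let $\fg$ be exceptional and let $e$ be regular in a Levi subalgebra of corank at least $2$. If $\Or$ is neither spherical nor the orbit $\widetilde A_2$ of $F_4$, then $e$ is positive.
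\end{lem}
\begin{proof}
Three cases are computed directly by Lemma \ref{3.2}, with $\fl=\fg$ and $\dim\fs=2$. The weight spaces are read off from the subalgebras $\So_9\subset F_4$, $\So_8\subset E_6$ and $\Sl_3^{\oplus3}\subset E_6$ respectively.
\begin{itemize}
\item $B_2$ in $F_4$. Up to sign the weight spaces are $\fg_{\epsilon_1}=\fg_{\epsilon_2}=V(4)$, $\fg_{(\epsilon_1\pm\epsilon_2)/2}=V(3)$ and $\fg_{\epsilon_1\pm\epsilon_2}=V(0)$. For $\tau=(2,0)$ we get $\kappa=4-2$.
\item $D_4$ in $E_6$. The weights are $\pm\epsilon_1,\pm\epsilon_2,\pm\epsilon_3$ with $\sum\epsilon_i=0$, and $\fg_{\epsilon_i}=V(6)\oplus V(0)$. For $\tau=(2,2,-4)$ we get $\kappa=3-2$.
\item $2A_2$ in $E_6$. Again $\epsilon_1+\epsilon_2+\epsilon_3=0$. One has $\fg_{\pm\epsilon_i}=V(4)\oplus V(2)\oplus V(0)$ and $\fg_{\epsilon_i-\epsilon_j}=V(0)$. For $\tau=(2,-2,0)$ each $c_{\epsilon_i}$ equals $1$, and $\kappa=3-2$.
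\end{itemize}

All other cases follow from \ref{5.3}(ii). We treat $E_6$, $E_7$, $E_8$ in this order. By Lemma \ref{5.4} and the preceding step, in $E_7$ and $E_8$ we may omit the labels which are proper Levi subalgebras of $E_6$ and $E_7$ respectively. The label $A_2+3A_1$ of $E_7$ lies in $D_5+A_1$, with component $A_2+2A_1$ in $D_5$, which appears in the table below. The label $2A_2+2A_1$ of $E_8$ lies in $E_6+A_1$, with component $2A_2+A_1$ in $E_6$, which is positive by Lemma \ref{5.4}.

The table lists the remaining labels, each with a classical Levi subalgebra and the Jordan type there.
$$\begin{array}{c|c|lll}
\fg&\text{Levi}&&&\\ \hline
F_4&B_3&A_2:(3,3,1)&&\\ \hline
E_6&D_5&A_2:(3,3,1^4)&A_2{+}A_1:(3,3,2,2)&A_2{+}2A_1:(3,3,3,1)\\
&&A_3:(4,4,1,1)&A_3{+}A_1:(5,2,2,1)&A_4:(5,5)\\ \hline
E_7&D_6&A_5'':(6,6)&(A_3{+}A_1)'':(4,4,2,2)&A_3{+}2A_1:(4,4,3,1)\\
&&&A_3{+}A_2:(5,3,3,1)&D_4{+}A_1:(7,2,2,1)\\ \hline
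E_8&D_7&2A_3:(5,4,4,1)&A_4{+}2A_1:(5,5,3,1)&D_4{+}A_2:(7,3,3,1)
\end{array}$$
None of these orthogonal types is in the list of \ref{1.4}, so all are positive by Proposition \ref{5.3}.
\end{proof}

\subsection{}\label{5.6}
Putting the cases together we obtain the classification.

\begin{thm}
Let $\Or=G.e$ be a nilpotent orbit in a complex simple Lie algebra. The following are equivalent.
\begin{itemize}
\item[(i)] $B$ has finitely many orbits in $\Or\cap\fn$, that is $Z$ has finitely many orbits in $\F_e$.
\item[(ii)] Every orbital variety of $\Or$ has a dense $B$ orbit.
\item[(iii)] The scheme $\F_e$ is generically reduced.
\item[(iv)] $\Or$ is one of the orbits {\rm(a)--(f)} of \ref{1.4}.
\end{itemize}
\end{thm}
\begin{proof}
Clearly (i) implies (ii), and (ii) is equivalent to (iii) by Lemma \ref{2.3}. By Propositions \ref{5.1} and \ref{5.2}, (iv) implies (i). If (iv) fails, then $e$ is positive by \ref{5.3}--\ref{5.5}, and Proposition \ref{3.1} gives an orbital variety without a dense $B$ orbit.
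\end{proof}

\bigskip
\centerline{INDEX OF NOTATION}
\bigskip

\begin{tabular}{ll}
\ref{1.1}&$B,\ \fn,\ \Or,\ \Or_\lambda,\ Z,\ \fz,\ \F_e$\\
\ref{1.2}&$\md(H:X),\ \md\Or$\\
\ref{1.3}&$r,\ m,\ \mu(\lambda)$\\
\ref{2.3}&$d,\ \X$\\
\ref{3.1}&even pair, $\fl(j),\ \kappa(\fl,\gamma)$\\
\ref{3.2}&$\fm,\ h,\ S,\ \fs,\ \fg_\alpha^j,\ V(k),\ c_\alpha,\ g(a,b)$\\
\ref{3.3}&$\rho,\ \theta,\ U,\ \fu,\ \fr,\ \W,\ B_\fb,\ N_\fb,\ \widetilde N_\fb$, limit, sufficient set\\
\ref{3.4}&$N_\fb(\alpha),\ \nu_\alpha,\ a_j$\\
\ref{4.1}&$v_{s,k},\ W,\ B_W,\ S',\ N',\ N''$\\
\ref{5.1}&$b_i,\ \delta$\\
\ref{5.3}&positive element
\end{tabular}

\end{document}
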